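\documentclass[envcountsame,11pt]{llncs}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,xspace}

\newcommand{\entry}{\textsc{BasisEntry}\xspace}
\newcommand{\sol}{\textsc{LpSol}\xspace}
\newcommand{\pth}{\textsc{Path}\xspace}
\newcommand{\act}[1]{\ensuremath{\mathsf{#1}}}
\DeclareMathOperator{\pay}{pay}

\title{The Complexity of the Simplex Method\\ Beyond Dantzig's Rule}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
The path taken by the simplex method is determined by its pivot rule. Fearnley
and Savani proved that predicting this path is PSPACE-complete under Dantzig's
rule. Adler, Papadimitriou, and Rubinstein conjectured that essentially all
known rules, apart from the shadow vertex rule, are intractable in this sense.
We prove PSPACE-completeness for Bland's rule, steepest edge, greatest
improvement, the least-index criss-cross rule, Cunningham's rule, Zadeh's rule
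with least-index tie-breaking, and Random-Edge. In each case it is
PSPACE-complete to decide whether a given variable enters the basis, whether a
given basis is visited, and which optimal solution is returned. In contrast, the
bases visited by Random-Facet on a generic linear program can be predicted in
randomized polynomial time. Our constructions also raise the lower bound for
Random-Edge in dimension $N$ from about $2^{N^{1/4}}$ to $2^{\Omega(\sqrt N)}$
pivots, and give an exponential lower bound for Zadeh's rule with least-index
tie-breaking.
\end{abstract}

\section{Introduction}

The simplex method solves a linear program by walking from one basis to the
next, and a \emph{pivot rule} decides which variable enters in each step. Klee
and Minty showed that the walk can be exponentially long under Dantzig's
original rule~\cite{KM72}, and superpolynomial examples have since been found
for the other well-known rules.

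A long walk may still be easy to predict. Fix a pivot rule, a linear program,
and an initial feasible basis. The problem \entry asks whether a given variable
ever enters the basis. The problem \sol asks whether a given variable is basic
at the end. The problem \pth asks whether a given basis is visited. Disser and
Skutella showed that \entry is NP-hard for Dantzig's rule~\cite{DS18}, and
Fearnley and Savani showed that \entry and \sol are PSPACE-complete for that
rule~\cite{FS15}.

The problem \pth is due to Adler, Papadimitriou, and Rubinstein~\cite{APR14}.
They proved that it is in P for the shadow vertex rule, and PSPACE-complete for
a rule designed for the purpose. They conjectured that it is PSPACE-complete for
essentially all other known rules, and asked for a proof that covers a large
class of rules. To our knowledge, Dantzig's rule is still the only natural pivot
rule for which any of the three problems is known to be PSPACE-hard. Our first
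main theorem adds six more.

\begin{theorem}\label{thm:det}
\entry, \sol, and \pth are PSPACE-complete for each of the following: Dantzig's
rule, Bland's rule, steepest edge, greatest improvement, the least-index
criss-cross rule, Cunningham's rule, and Zadeh's rule with least-index
tie-breaking.
\end{theorem}

We call the first four rules \emph{greedy}. One family of programs is hard for
all of them, however ties are broken, and even if the rule changes from pivot to
pivot. A dual rule is a primal rule applied to the dual program, so the dual
versions are covered too.

For a randomized rule, each problem asks whether the event in question has
probability at least $2/3$ or at most $1/3$, under the promise that one of these
holds. Our second main theorem concerns the rule that picks an improving
variable uniformly at random.

\begin{theorem}\label{thm:rand}
\entry, \sol, and \pth are PSPACE-complete for Random-Edge.
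\end{theorem}

The constructions also give new bounds on running times. For Random-Edge on
linear programs, the best previous bound that we know of is
$2^{\tilde\Omega(N^{1/4})}$, by Friedmann, Hansen, and Zwick~\cite{FHZ11}; see
also~\cite[Table~1]{DM26}. For Zadeh's rule, the exponential bound of Disser,
Friedmann, and Hopp uses a tie-breaking rule crafted for their
instances~\cite{DFH23}.

\begin{theorem}\label{thm:lower}
There is a family of linear programs over combinatorial cubes of dimension $N$
on which Random-Edge makes $2^{\Omega(\sqrt N)}$ pivots with probability
$1-2^{-\Omega(\sqrt N)}$. There is a family with $N$ variables on which Zadeh's
rule with least-index tie-breaking makes $2^{\Omega(N)}$ pivots.
\end{theorem}

Adler et al.\ also list Random-Facet~\cite{Kal92,MSW96}, and here the answer is
different. Call a bounded, nondegenerate program \emph{generic} if no nonbasic
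variable has reduced cost zero at any feasible basis. For the greedy rules, \pth
remains PSPACE-complete on generic programs.

\begin{theorem}\label{thm:facet}
For Random-Facet on generic programs, \pth is in promise-BPP.
\end{theorem}

Together with the shadow vertex result, these theorems treat every type of rule
listed in~\cite{APR14} except the primal-dual method, which that paper places
outside its framework. We do not treat Zadeh's rule with arbitrary tie-breaking.
Already for Markov decision processes, some way of breaking ties always makes
that rule finish in linearly many steps; see~\cite{DFH23}.

\paragraph{\bf Techniques.}
Fearnley and Savani work with Markov decision processes (MDPs). We allow the
transition probabilities to be arbitrary signed numbers, and call the result a
\emph{network}. We show that a network still defines a product of simplices if
its feedback is weak enough. Negation then costs nothing. Weak feedback is also
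all that we need, since only the sign of a reduced cost determines whether a
variable may enter.

Under Bland's rule, a variable enters only when all variables of smaller index
have been optimized. This suits recursion better than iteration, so we reduce
from quantified Boolean formulas. We first encode a formula as a local search for
an independent set in a directed acyclic graph, with a fixed priority order on
the vertices. We then force each rule to respect that order. For the greedy
rules we do this by scaling. For Cunningham's rule and Random-Edge we keep
undoing the progress of all vertices but one, and the proof applies to every run
that satisfies a fairness condition. For Zadeh's rule, an exponentially long
warm-up writes the priorities into the rule's own counters. The criss-cross rule
has no ratio test, and gets a direct reduction.

\paragraph{\bf Related work.}
Exponential lower bounds for greatest improvement, Bland's rule, and steepest
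edge go back to~\cite{Jer73,AC78,GS79}. Amenta and Ziegler unified them using
deformed products~\cite{AZ99}, and our acyclic networks are of this kind.
Black~\cite{Bla26} and Disser, Loho, Maat, and Mosis~\cite{DLMM26} give lower
bounds for whole classes of rules. Hansen and Zwick prove a bound of
$2^{\Omega(\sqrt{N\log N})}$ for Random-Edge on abstract cubes, which need not
come from linear programs~\cite{HZ16}. The recently reported disproof of the
polynomial Hirsch conjecture (see the account in~\cite{BDM26}) does not yield
our results, since diameters are at most quasi-polynomial~\cite{KK92}.

Several of our gadgets adapt earlier ones. Cycles that hide a large gain until
they are closed are due to Friedmann~\cite{F09} and Fearnley~\cite{F10}. Such
cycles were used against Random-Edge in~\cite{FHZ11} and against Cunningham's
rule in~\cite{AF17}. A counter with two cycles per bit appears
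in~\cite{F11,DFH23}. Disser and Mosis made Dantzig's rule and greatest
improvement imitate Bland's rule by putting a small step before each large
one~\cite{DM23}. Storing the answer in a state that ends up indifferent between
its actions is taken from~\cite{FS15}.

\paragraph{\bf Roadmap.}
Section~\ref{sec:prelim} defines the pivot rules and networks.
Section~\ref{sec:ins} introduces the local search that we simulate.
Section~\ref{sec:overview} specifies the four constructions, and
Section~\ref{sec:proof} derives the theorems. The lemmas are proved in the
appendices.

\section{Preliminaries}\label{sec:prelim}

\paragraph{\bf Pivot rules.}
We consider programs $\max\{c^\top x: Ax=b,\ x\ge0\}$ with indexed variables. We
assume that they are nondegenerate, so the basic variables of every feasible
basis are positive. A variable is \emph{improving} if its reduced cost is
positive. Its \emph{direction} is the change in the basic variables when it is
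raised by one unit. The rules choose an improving variable as follows.
\begin{itemize}
\item \emph{Bland's rule} takes the least index, and \emph{Dantzig's rule} the
largest reduced cost.
\item \emph{Greatest improvement} takes the largest increase in the objective.
\item \emph{Steepest edge} takes the largest ratio of reduced cost to the
$\ell_p$-norm of the direction. Any $p\in\{1,2,\dots,\infty\}$ is allowed, and
the entering coordinate may be included in the norm or not.
\item \emph{Cunningham's rule} scans the variables cyclically by increasing
index, and pivots on each one that is improving when it is scanned.
\item \emph{Zadeh's rule} takes the least \emph{count}, that is, the least number
of previous entries. Ties go to the least index.
\item \emph{Random-Edge} chooses uniformly at random.
\end{itemize}
The \emph{least-index criss-cross rule}~\cite{Ter85} may visit infeasible bases,
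but on our programs it never does. At a feasible basis, it picks the same
entering variable as Bland's rule. The leaving variable is the one of least index
among those that are negative in the direction.

All three problems are in PSPACE, because a run has at most exponential length
and can be simulated. For Random-Edge we also use that polynomial space is closed
under randomization~\cite{BCP83}.

\paragraph{\bf Networks.}
A \emph{network} has $N$ \emph{states}, and each state $s$ has its own set $A_s$
of \emph{actions}. Each action $a$ has a \emph{payoff}
$\pay(a)=r_a+\sum_t p_{a,t}V(t)$, which is an arbitrary rational affine function
of the \emph{values} $V(t)$ of the states. Given a right-hand side $b$, the
network defines the program
\begin{equation}\label{eq:lp}
\max\sum_a r_ax_a\quad\text{subject to}\quad
\sum_{a\in A_s}x_a=b_s+\sum_a p_{a,s}x_a\ \text{ for all }s,\qquad x\ge0 .
\end{equation}
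We identify actions with variables. A \emph{policy} $\sigma$ picks one action at
each state. The program is \emph{regular} if every policy is a basis whose basic
variables are all positive.

In a regular program, the dual solution at $\sigma$ is the solution of
$V(s)=\pay(\sigma(s))$. The reduced cost of $a\in A_s$ is therefore
$\pay(a)-V(s)$, which we call its \emph{appeal}, as in~\cite{FS15}. Replacing
$\sigma(s)$ by $a$ gives an adjacent nondegenerate feasible basis, so this
\emph{switch} is exactly the pivot on $a$. Hence the feasible region is
combinatorially a product of simplices, and it is a cube if every state has two
actions.

\paragraph{\bf Modules.}
A network is \emph{modular} if its states are partitioned into \emph{modules}
$1,2,\dots$, and every action $a\in A_s$ has a payoff of the form
\[
\pay(a)=(1-q_a)V(t_a)+q_ae_a .
\]
Here $t_a$ is a state in the module of $s$, the number $q_a$ lies in $[0,1]$, and
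the \emph{exit payoff} $e_a$ is affine. We require that the arcs $s\to t_a$ with
$q_a=0$ form no cycle. Unless we say otherwise, each state is a module of its own
and $q_a=1$. The next lemma is proved in Appendix~\ref{app:regular}.

\begin{lemma}\label{lem:regular}
Let $W\ge1$ and $B=(3NW)^N$. Suppose that, in every exit payoff of a modular
network, the constant term and the coefficients of states in earlier modules are
at most $W$ in absolute value, and all other coefficients are at most $1/B$ in
absolute value. Put $b_s=(3NW)^{-i}$ for $s$ in module $i$. Then the
program~\eqref{eq:lp} is regular, and $|V(s)|\le B$ for every state and every
policy.
\end{lemma}

\section{Insertion Processes}\label{sec:ins}

Throughout, $\Phi=Q_1x_1\cdots Q_nx_n\,\varphi$ is a quantified Boolean formula,
where $\varphi$ is built from literals with $\wedge$ and $\vee$. Deciding whether
$\Phi$ is true is PSPACE-complete~\cite{SM73}. We write $\Phi(x_1,\dots,x_i)$ for
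its truth value once the first $i$ variables are fixed.

An \emph{insertion process} consists of a directed graph on $\{1,\dots,m\}$, in
which every edge $j\to i$ has $j<i$, and a permutation $r$ that gives each vertex
a \emph{rank}. The process maintains an independent set $I$, which is initially
empty. A vertex is \emph{free} if neither it nor any of its in-neighbours is in
$I$. Each step \emph{inserts} the free vertex of least rank, and \emph{evicts}
its out-neighbours from $I$.

Every step increases $\sum_{i\in I}2^{m-i}$, so there are fewer than $2^m$ steps.
The final set $I^*$ contains a vertex if and only if it contains none of its
in-neighbours, so $I^*$ is easy to compute. The order of the insertions is not,
as we show in Appendix~\ref{app:ins}.

\begin{lemma}\label{lem:ins}
Given $\Phi$, one can compute in polynomial time an insertion process with
$m=O(n+|\varphi|)$ vertices and at least $2^n$ steps, and two vertices $y$ and
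$w$ with the following properties. Both are inserted and never evicted, and $y$
is inserted before $w$ if and only if $\Phi$ is true.
\end{lemma}

\section{Overview}\label{sec:overview}

Fix $\Phi$ and the process from Lemma~\ref{lem:ins}. Each construction below
yields, in polynomial time, a program, an initial policy, and a target policy
$\sigma^*$. Each has an \emph{output state} $o$ with actions \act{off} and
\act{on}. The action \act{off} has payoff $0$ and is used initially. We denote
the action \act{on} at $o$ by $a^*$, and $\sigma^*$ uses $a^*$. We call a run
\emph{correct} if either
\begin{itemize}
\item $\Phi$ is true and the run ends at $\sigma^*$, or
\item $\Phi$ is false and $a^*$ never enters.
\end{itemize}

In three of the constructions, each vertex $i$ has an \emph{output} $O_i$, which
is meant to be $1$ if $i\in I$ and $0$ otherwise. The payoff of $a^*$ is then
$2O_y-O_w-1$. It is positive only while $y\in I$ and $w\notin I$, and it is zero
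once both have been inserted. So $o$ remembers which of them came first.

\subsection{The greedy rules}\label{sec:greedy}

Let $\Lambda=4^{m+1}$, $\Gamma=8m\Lambda$, $E=\Gamma^{m+1}$, and
$\varepsilon_i=4^{-r(i)}E^{-2}$. Vertex $i$ has two states $\alpha_i$ and
$\beta_i$, and $O_i=V(\beta_i)$. The payoffs and right-hand sides are as follows.
\[
\begin{array}{c|c|c|c}
\ \text{state}\ &\ \act{off}\ &\act{on}&b\\\hline
\alpha_i&\ -1/2\ &\ 1-\Lambda\sum_{j\to i}O_j\ &\varepsilon_i\\
\beta_i&0&V(\alpha_i)&\ \Gamma^{m+1-i}\ \\
o&0&2O_y-O_w-1&1
\end{array}
\]
The actions at the states $\beta_i$ and $o$ get the smallest indices. Next come
the actions \act{off} at the $\alpha_i$, and then the actions \act{on} at the
$\alpha_i$ in order of rank.

We make two changes to~\eqref{eq:lp}. First, we substitute
$x_a=\varepsilon_ix'_a$ for both actions at $\alpha_i$. Second, for each $i$ we
add a variable $\mu_i\ge0$ with cost zero and the constraint
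$\mu_i=1+E^5x'_a$, where $a$ is the action \act{off} at $\alpha_i$. The $\mu_i$
belong to every feasible basis. These changes affect the scores that the rules
assign to switches, but not which switches are improving.

Initially every state is \act{off}. In $\sigma^*$, the states $\alpha_i$ and
$\beta_i$ are \act{on} exactly for $i\in I^*$. An insertion starts with a switch
at $\alpha_i$. No other vertex sees this switch while $\beta_i$ is \act{off}, and
this lets us choose its score freely.

\subsection{The criss-cross rule}\label{sec:cc}

Here we need the variable that leaves in each switch to have the least index
among all variables that decrease. We encode $\Phi$ directly. Let $S$ be the
number of literal occurrences in $\varphi$, and let $M=S+3$.

\paragraph{\bf The counter.}
There are states $z_0,\dots,z_n$. We write $x_k=V(z_k)$ and $x_{-1}=0$. The two
actions at $z_k$ have payoffs $x_{k-1}$ and $1-x_{k-1}$. This is a Klee--Minty
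cube: $z_k$ has an improving action if and only if $x_k=0$, and switching it
complements $x_k,\dots,x_n$. For $0\le k\le n$ let
\[
g_k=-M(x_0+x_k)-M\sum_{l>k}2^{n-l}(1-x_l).
\]

\paragraph{\bf Flags and formulas.}
Each \emph{level} $k\in\{0,\dots,n\}$ has three states $Y_k^0,Y_k^1,Z_k$, called
\emph{flags}. A flag has an action \act{up} with payoff $0$, and an action
\act{down} with payoff
\[
g_k+1\ \text{ at }Z_k,\qquad 2g_k+2C_k^v+1-V(Z_k)\ \text{ at }Y_k^v .
\]
The affine expressions $C_k^v$ encode monotone formulas, with $0$ for true and
any negative integer for false. The literals $x_k$ and $\neg x_k$ are encoded by
$x_k-1$ and $-x_k$. We encode $e\wedge e'$ by $e+e'$. We encode $e\vee e'$ by the
value of a new \emph{or-state}, whose first action has payoff $e$ and whose
second has payoff $e'-Mx_0$. Let $C_n^1$ encode $\varphi$, let $C_n^0$ encode
$\neg\varphi$ with the negation pushed to the literals, and let
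\[
C_{k-1}^v=\begin{cases}
V(Y_k^{1-v})\vee C_k^v&\text{if }(Q_k,v)\in\{(\exists,1),(\forall,0)\},\\
V(Y_k^{1-v})\wedge C_k^v&\text{otherwise.}\end{cases}
\]
The payoff of $a^*$ is $-V(Y_0^1)$. While $x_k=1$, the flags at level $k$ store
$\Phi(x_1,\dots,x_{k-1},0)$. The flag $Z_k$ locks them once they have been
written.

\paragraph{\bf The order.}
List the states as follows: $z_0,\dots,z_n$; then the $Z_k$; then, for
$k=n,\dots,0$, the new or-states of $C_k^0$ and $C_k^1$ from the leaves upwards,
followed by $Y_k^0$ and $Y_k^1$; and finally $o$. Payoffs involve only earlier
states, so Lemma~\ref{lem:regular} applies, with $W$ the largest absolute value
of a coefficient or constant.

The \emph{fast} actions are the actions \act{down} and all actions at or-states
and at $o$. They get the smallest indices, in the \emph{reverse} order of their
states. They are followed, for $k=n,\dots,0$, by \act{up} at $Y_k^0$, $Y_k^1$,
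$Z_k$, and then by the two actions at $z_k$. In the initial policy and in
$\sigma^*$, all flags are \act{up} and all or-states use their first action.
Initially every $x_k$ is $0$, and in $\sigma^*$ every $x_k$ is $1$.

\subsection{Cunningham's rule and Random-Edge}\label{sec:fair}

These rules do not leave an improving variable waiting for long. So an insertion
has to be a long job, whose progress we can undo. The construction has integer
parameters $K\ge2$ and $H\ge1$. Let $\ell=5K$ and $L=2K(H+6)$.

Each vertex $i$ has a \emph{loop} $c_{i,1},\dots,c_{i,2L}$, a state $p_i$, and a
\emph{delay line} $d_{i,1},\dots,d_{i,2\ell}$. These states have two actions,
\act{stop} and \act{go}. Let $B=(6N)^N$, $\delta=B^{-3}$, $\eta=\delta^2$,
$\kappa=\delta^3$, and $s_k=k/(200\ell)$. We use the abbreviations
\begin{align*}
O_i&=V(c_{i,2L}),& D_i&=1-2\sum_{j\to i}O_j,&
S_i&=2V(p_i)-2\sum_{r(j)<r(i)}V(p_j)-1,\\
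\tau_i&=V(d_{i,2\ell})-s_{2\ell},&
\rho&=\sum_i\bigl(V(d_{i,\ell})-s_\ell\bigr),&
R_{i,k}&=\kappa(k-2L)+\delta\bigl([k\le L]\rho+(2L-k)\tau_i\bigr),
\end{align*}
where $[k\le L]$ is $1$ if $k\le L$ and $0$ otherwise. The payoffs are as follows.
\[
\begin{array}{c|c|l}
\ \text{state}\ &\ \act{stop}\ &\ \act{go}\\\hline
c_{i,k}&R_{i,k}&\ (1-\eta)O_i+\eta D_i\text{ if }k=1,\quad V(c_{i,k-1})\text{ if }k>1\\
p_i&0&\ 1-2O_i-2\sum_{j\to i}O_j\\
d_{i,k}&s_k&\ S_i\text{ if }k=1,\quad V(d_{i,k-1})\text{ if }k>1
\end{array}
\]
The payoff of $a^*$ is $2O_y-O_w-1$. Along each loop and each delay line, the
actions \act{go} get consecutive \emph{decreasing} indices.

The loops are modules $1,\dots,m$. In a loop, \act{go} has $q_a=\eta$ at the
first state and $q_a=0$ elsewhere. They are followed by the $p_i$, the states of
the delay lines, and $o$. Since $2L\delta\le1/B$, Lemma~\ref{lem:regular} applies
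with $W=2$. Initially every state other than $o$ is stopped. In $\sigma^*$, the
states that use \act{go} are those in the loops of $I^*$.

A loop is \emph{complete} if none of its states is stopped, and complete loops
represent $I$. The state $p_i$ detects whether $i$ is free, and $S_i$ is positive
for the free vertex of least rank. That vertex's delay line then fills. Halfway
through, $\rho$ changes from $0$ to about $1$. Each of these two values clears
one half of every incomplete loop, so no loop closes by accident. When the line
is full, $\tau_i$ closes loop $i$ quickly.

\subsection{Zadeh's rule}\label{sec:zadeh}

Let $h=2m+7$, $M=100m2^h$, $W=M^{2m+2}$, $B=(3NW)^N$, $\delta=B^{-3}$, and
$\eta=\delta^2$.

\paragraph{\bf The clock.}
For $0\le k<h$ and $b\in\{0,1\}$ there is a loop $(k,b)$ with two states
$s^0_{k,b}$ and $s^1_{k,b}$, called its \emph{sides}. There is one more state
$p$. Let $X_h=0$ and
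\[
X_k=V(s^0_{k,0})+V(s^0_{k,1}),\qquad D_{k,b}=(2b-1)(2X_{k+1}-1),\qquad
\rho=1-2X_0 .
\]
For $e\in\{0,1\}$, the state $p$ has an action $e$ with payoff $(-1)^e\rho$. Side
$e$ of loop $(k,b)$ has three actions:
\begin{align*}
\pay(\act{stop})&=(-1)^{e+1}\delta\rho,\\
\pay(\act{go}')&=(1-\eta)V(s^{1-e}_{k,b})+\eta D_{k,b},\\
\pay(\act{go})&=(1-\eta)V(s^{1-e}_{k,b})+\eta\bigl(D_{k,b}+\delta V(p)\bigr).
\end{align*}
\emph{Group} $e$ consists of the actions $\act{go}'$ on side $e$ by increasing
$k$, then action $e$ at $p$, and then the actions \act{go} on side $e$. Within the
clock, the index order is: all actions \act{stop}, then group $1$, then
group~$0$.

Loop $(k,b)$ is \emph{set} in an integer $t$ if bit $k$ of $t$ is $1$ and bit
$k+1$ is $b$. For $0\le t<2^h$ and $e=t\bmod2$, we define a clock policy
$\sigma_t$. In it, $p$ uses action $e$, and side $e$ of every loop uses \act{go}.
Side $1-e$ uses \act{go} if the loop is set in $t$, and \act{stop} otherwise.
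Having both \act{go} and $\act{go}'$ lets a loop keep pivoting while it is
complete, so its counts never fall behind.

\paragraph{\bf The vertices.}
A state $z$ has an action \act{on} with payoff $1-2X_{h-1}$, and an action
\act{off} with payoff $0$. Each vertex $i$ has a state $v_i$, and $O_i=V(v_i)$.
With $k(i)=m+4-r(i)$, its actions are
\begin{gather*}
\pay(\act{in})=1-2\sum_{j\to i}O_j,\qquad \pay(\act{out})=-M^{2i+1}V(z),\\
\pay(\act{idle})=M^{2i}(4X_{k(i)}-2)+M^{2i+1}(V(z)-1).
\end{gather*}
The payoff of $a^*$ is $2O_y-O_w-1-M^{2m+2}V(z)$. The actions \act{out} get the
smallest indices of all, followed by \act{off} at $z$. The remaining indices are
arbitrary, subject to the order within the clock.

The modules are the loops by decreasing $k$, followed by $p,z,v_1,\dots,v_m,o$.
We take $q_a=\eta$ for \act{go} and $\act{go}'$, and apply
Lemma~\ref{lem:regular}. The initial policy consists of $\sigma_0$, \act{on} at
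$z$, and \act{in} at every $v_i$. The policy $\sigma^*$ consists of
$\sigma_{2^h-1}$, \act{off} at $z$, \act{in} for $i\in I^*$, and \act{out} for
$i\notin I^*$.

In the first half of the clock's run, $v_i$ alternates between \act{in} and
\act{idle} at the frequency of bit $k(i)$. This spreads the counts so far apart
that Zadeh's rule afterwards follows the ranks.

\section{The proof}\label{sec:proof}

\subsection{Correctness of the constructions}

The first two lemmas are proved in Appendices~\ref{app:greedy} and~\ref{app:cc}.

\begin{lemma}\label{lem:greedy}
On the program of Section~\ref{sec:greedy}, every run in which each pivot is
chosen by one of the four greedy rules is correct.
\end{lemma}

\begin{lemma}\label{lem:cc}
On the program of Section~\ref{sec:cc}, the criss-cross rule makes the same pivots
as Bland's rule, and this run is correct.
\end{lemma}

For Section~\ref{sec:fair}, we divide a run into consecutive intervals of pivots,
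called \emph{epochs}. The bases of an epoch include those just before its first
pivot and just after its last. After the run has ended, all epochs are empty. We
use three conditions.
\begin{description}
\item[(F1)] No variable is improving at every basis of an epoch.
\item[(F2)] No epoch contains $K$ pivots, adjacent or not, whose entering
variables have indices $j,j-1,\dots,j-K+1$ in this order.
\item[(F3)] If $S_i\ge1/2$ throughout $H$ consecutive epochs, then at their end
every state of delay line $i$ uses \act{go}.
\end{description}
A run is \emph{$K$-fair} if some division satisfies (F1) and (F2). This notion
does not refer to our construction. For $H=10K$, condition (F3) follows from
(F1). Indeed, while $S_i\ge1/2$, the longest prefix of the line that uses
\act{go} cannot shrink, and \act{go} is improving at the next state. The following
lemma is proved in Appendix~\ref{app:fair}.

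\begin{lemma}\label{lem:fair}
Consider a run on the program of Section~\ref{sec:fair} whose first $2^m(H+6)$
epochs satisfy (F1)--(F3). Then the run is correct, and it has at least as many
pivots as the insertion process has steps. In particular, if $H=10K$, then every
$K$-fair run is correct.
\end{lemma}

The last two lemmas concern Section~\ref{sec:zadeh}, and are proved in
Appendices~\ref{app:clock} and~\ref{app:zadeh}. \emph{Round} $t$ is the passage of
the clock from $\sigma_{t-1}$ to $\sigma_t$.

\begin{lemma}\label{lem:clock}
On the clock, Zadeh's rule passes through
$\sigma_0,\sigma_1,\dots,\sigma_{2^h-1}$ and then terminates. In round $t$, every
action in groups $0$ and $1$ has count at least $\lfloor(t-1)/2\rfloor$. At
$\sigma_t$, and throughout round $t$ after its first pivot, we have:
\begin{itemize}
\item $|X_k-1|\le1/B$ if bit $k$ of $t$ is $1$;
\item $-2^{h+1}\le X_k\le1/B$ if bit $k$ of $t$ is $0$;
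\item $X_{h-1}\ge-1/B$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{lem:zadeh}
On the program of Section~\ref{sec:zadeh}, the run of Zadeh's rule is correct.
\end{lemma}

\subsection{\entry, \sol, and \pth are PSPACE-complete}

In a correct run, the following are equivalent: $\Phi$ is true; $a^*$ enters;
$a^*$ is in the final basis; and $\sigma^*$ is visited. Cunningham's rule is
$2$-fair, with one scan of the variables as an epoch. So Lemmas~\ref{lem:greedy},
\ref{lem:cc}, \ref{lem:fair}, and~\ref{lem:zadeh} prove Theorem~\ref{thm:det}.

For Random-Edge, take $K=16m$ and $H=400$. Give each variable an independent
Poisson process of rate $1$, and let the variable enter whenever its process
fires while it is improving. The resulting sequence of pivots is distributed as a
run of Random-Edge. Let the epochs be time intervals of length $K/8$. The time
needed for $k$ given processes to fire in a given order is a sum of $k$
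independent exponential variables. Chernoff bounds therefore give the following.
\begin{itemize}
\item A given process fails to fire in a given epoch with probability $e^{-K/8}$.
If all processes fire, then (F1) holds.
\item The processes $j,\dots,j-K+1$ fire in order in a given epoch with
probability $\Pr[\mathrm{Poisson}(K/8)\ge K]\le(e/8)^K\le e^{-K}$. If this happens
for no $j$, then (F2) holds.
\item The $10K$ actions \act{go} of a given delay line fail to fire in order
within $H$ given consecutive epochs with probability
$\Pr[\mathrm{Poisson}(50K)<10K]\le e^{-K}$. If they do fire in order, then (F3)
holds for this line and these epochs.
\end{itemize}
Here $N=m(2L+2\ell+1)+1=\Theta(m^2)$. So the hypothesis of Lemma~\ref{lem:fair}
fails with probability $O(2^mNe^{-2m})=2^{-\Omega(m)}$. This is below $1/3$ after
padding $\Phi$ with unused variables, which proves Theorem~\ref{thm:rand}.

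\paragraph{\bf Unique optima.}
The hardness of \sol requires several optimal solutions, but that of \entry does
not. Subtract $1/2$ from the payoff of $a^*$ in any of the constructions. No
payoff depends on $V(o)$, so the same proofs show that $a^*$ enters if and only if
$\Phi$ is true. Every nonbasic appeal at the final policy is now negative, so the
optimum is unique.

For the greedy rules we can do more. Subtract a sufficiently small
$\varepsilon>0$ instead, give \act{off} at $o$ the last index, and make the
program generic by a much smaller perturbation of the objective. Polynomially many
bits suffice. Along the runs in Appendix~\ref{app:greedy}, all nonbasic appeals
outside $o$ are at least $1/2$ in absolute value, and the comparisons of scores
that we use are strict. So the only change is a last pivot away from $\sigma^*$,
and \pth is PSPACE-complete on generic programs.

\subsection{The lower bounds}

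Apply the Random-Edge construction to a formula with $n$ variables and
$\varphi=x_1$. Then $m=\Theta(n)$, and the feasible region is a cube of dimension
$N=\Theta(n^2)$. By Lemmas~\ref{lem:ins} and~\ref{lem:fair}, there are at least
$2^n$ pivots with probability $1-2^{-\Omega(n)}$. The program of
Section~\ref{sec:zadeh} has $O(h)$ variables, and Zadeh's rule makes at least
$2^h-1$ pivots in its clock. This proves Theorem~\ref{thm:lower}.

\subsection{Random-Facet is tractable}

Random-Facet is the following procedure $\mathrm{RF}(F,A)$, where $F$ is a set of
variables and $A\subseteq F$ is a feasible basis. Initially $F$ contains all
variables. If $F=A$, return $A$. Otherwise choose $j\in F\setminus A$ uniformly,
and let $A'=\mathrm{RF}(F\setminus\{j\},A)$. If $j$ is not improving at $A'$,
return $A'$. Otherwise pivot on $j$ to obtain $A''$, and return
$\mathrm{RF}(F,A'')$.

In a generic program, $A'$ is the unique optimal basis within $F\setminus\{j\}$.
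It does not depend on the random choices in the first recursive call, and it can
be found in polynomial time. The bases visited in that call have objective value
at most that of $A'$, and all later bases have larger value.

Given a basis $A^*$, we therefore follow only one of the two calls. We accept if
$A=A^*$, and otherwise reject if $F=A$. If neither holds, we choose $j$ and compute
$A'$. If the value of $A^*$ is at most that of $A'$, we continue with
$(F\setminus\{j\},A)$. If it is larger, we continue with $(F,A'')$, or reject if
$j$ is not improving. By induction, we accept with exactly the probability that
$A^*$ is visited.

No variable $j$ is chosen twice. Either it is removed from $F$, or all later bases
are better than $A'$ and so contain $j$. The procedure thus takes polynomial time,
which proves Theorem~\ref{thm:facet}.

\appendix

\section{Proof of Lemma~\ref{lem:regular}}\label{app:regular}

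\begin{proof}
Fix a policy $\sigma$. Let $P$ be the matrix with entry $1-q_{\sigma(s)}$ in
position $(s,t_{\sigma(s)})$ and zeros elsewhere. Let $Q$ be the diagonal matrix of
the $q_{\sigma(s)}$, and write the vector of exit payoffs as $e+EV$. The condition
on cycles gives $P^k\to0$. Since $(I-P)\mathbf1=Q\mathbf1$, the matrix
$(I-P)^{-1}Q$ is stochastic, and it only links states of the same module. So
$G=(I-P)^{-1}QE$ and $g=(I-P)^{-1}Qe$ obey the bounds assumed for $E$ and $e$.

It follows that $b_s|G_{st}|\le b_t/(3N)$ for all $s$ and $t$. If $t$ is in an
earlier module than $s$, this holds because $b_s\le b_t/(3NW)$. Otherwise it holds
because $b_s\le(3NW)^{N-1}b_t$. Viewing $b$ as a row vector, we get $b|G|\le b/3$,
so $I-G$ is invertible.

The row vector $u$ of basic variables satisfies $u(I-P-QE)=u(I-P)(I-G)=b$. Hence
$\sigma$ is a basis, and
\[
u(I-P)=b\sum_{k\ge0}G^k\ge b-\sum_{k\ge1}3^{-k}b=b/2 .
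\]
Multiplying by $\sum_kP^k\ge I$ gives $u\ge b/2>0$. Finally, $V=g+GV$ gives
$b|V|\le1/3+b|V|/3$. So $b|V|\le1/2$, and $|V(s)|\le B$. \qed
\end{proof}

\section{Proof of Lemma~\ref{lem:ins}}\label{app:ins}

\subsection{Registers}

We treat a vertex as a Boolean variable that is true when the vertex is
\emph{present} in $I$. Suppose that we have a list of vertices called
\emph{registers}, each with a \emph{guard}, which is a formula in the earlier
registers. Immediately before each register we place a circuit of new
\textsc{Nor} gates that computes the negation of its guard. Each gate is a vertex
whose in-neighbours are its inputs. The output gate is the only in-neighbour of the
register. The gates get the smallest ranks, in topological order.

Consider the steps that follow the insertion of a register, or the start of the
process, until no gate is free. Each step inserts the first free gate, and changes
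only that gate and later vertices. So the gates are inserted in topological order,
and none of those inserted is evicted during these steps. At the end, a gate is
present if and only if none of its inputs is, so all circuits are evaluated
correctly. A register has been evicted if and only if its output gate was inserted.

The process therefore acts on the registers as follows. It inserts the absent
register of least rank whose guard is true. It then \emph{sweeps} through the list,
and removes each register whose guard has become false. Below we look only at the
states that follow a sweep.

\subsection{The proof}

The list of registers is
\[
u_0^0,u_0^1,\ \dots,\ u_{n+1}^0,u_{n+1}^1,\quad F_n^0,F_n^1,\ \dots,\ F_1^0,F_1^1,
\quad w,\ y .
\]
Let $x_{-1}=0$ and $x_i=u_i^0\vee u_i^1$. Let
$T_{n+1}=\varphi(x_1,\dots,x_n)\wedge\neg x_{n+1}$. For $1\le i\le n$, let $T_i$ be
$\neg F_i^0\vee\neg F_i^1$ if $Q_i=\exists$, and $\neg F_i^0\wedge\neg F_i^1$ if
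$Q_i=\forall$. The guards are
\[
u_i^b:\ x_{i-1}=b,\qquad F_i^b:\ \neg(x_i=b\wedge T_{i+1}),\qquad w:\ x_0,\qquad
y:\ w\vee(x_0\wedge T_1).
\]
Omitting superscripts, the registers are ranked in the order
\[
y;\quad u_{n+1};\quad u_n,F_n;\quad\dots;\quad u_2,F_2;\quad u_1,w,F_1;\quad u_0 .
\]
This uses $O(n+|\varphi|)$ vertices.

If $x_j=0$, then one of the registers $u_j$ is free. So a register $u_i$ is inserted
only when $x_i=0$ and $x_j=1$ for all $j>i$. The sweep then removes
$u_{i+1}^0,u_{i+2}^1,\dots,u_{n+1}^1$. Thus $x_0\cdots x_{n+1}$ counts in binary
through all of its values, and there are at least $2^n$ steps.

For $1\le i\le n$, call level $i$ \emph{finished} if $x_i=\dots=x_{n+1}=1$ and all
$F_j$ with $j>i$ are present. In that case $T_{i+1}$ is false, and the level stays
finished until some $u_j$ with $j<i$ is inserted. We claim:
\begin{itemize}
\item[$(*)$] A register $F_i$ is inserted only when level $i$ is finished, and $w$
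only when level $1$ is finished. A register $u_i$ is inserted only when all $F_j$
with $j>i$ are present.
\end{itemize}
Indeed, no register of smaller rank is free at such a moment. This forces the
relevant $x_j$ to be $1$, and so $T_{n+1}$ is false. If $T_{j+1}$ is false and
neither $F_j$ is free, then both are present, and so $T_j$ is false. The claim
follows by downward induction.

For $1\le i\le n+1$, an \emph{$i$-block} is a maximal period in which $x_0=1$ and
$x_1,\dots,x_{i-1}$ are constant. We show by downward induction that $T_i$ is true
at some time in an $i$-block if and only if $\Phi(x_1,\dots,x_{i-1})$ is true. For
$i=n+1$ this holds because the block starts with $x_{n+1}=0$.

For $i\le n$, the block consists of two $(i+1)$-blocks, with $x_i=0$ and $x_i=1$. By
$(*)$, both $F_i$ are present just before it starts. So $F_i^b$ is removed in the
block if and only if $T_{i+1}$ is true at some time with $x_i=b$. By induction, this
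happens if and only if $\Phi(x_1,\dots,x_{i-1},b)$ is true. All such times come
before level $i$ is finished, and hence before any $F_i$ is inserted in this block.
So at some time the absent registers $F_i^b$ are exactly those for which
$\Phi(x_1,\dots,x_{i-1},b)$ is true, and no other $F_i^b$ is ever absent in the
block. This completes the induction.

The guards of $w$ and $y$ are false before the unique $1$-block. In that block, $w$
is inserted when level $1$ is finished, before any $F_1$ is inserted, and it is never
removed. If $\Phi$ is true, then $T_1$ becomes true before level $1$ is finished, and
stays true until $w$ is present. So $y$ is inserted before $w$, and its guard stays
true. If $\Phi$ is false, then the guard of $y$ first becomes true when $w$ is
inserted, and it stays true. \qed

\section{Proof of Lemma~\ref{lem:greedy}}\label{app:greedy}

\paragraph{\bf Regularity.}
Fix a policy, and let $u(s)$ be the unscaled basic variable at $s$. The constraints
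are triangular. They give $u(o)=1$,
\[
u(\alpha_i)=\varepsilon_i+[\beta_i\text{ is }\act{on}]\,u(\beta_i),\qquad
|u(\beta_i)-\Gamma^{m+1-i}|\le2+\Lambda\sum_{k>i}|u(\alpha_k)| .
\]
By downward induction, $|u(\beta_i)-\Gamma^{m+1-i}|\le\Gamma^{m+1-i}/2$. So the
program is regular. The same recursion shows that raising an unscaled variable by one
unit changes every unscaled variable by at most $E$. Also, $u(s)$ does not depend on
the action used at $s$. So a switch at $s$ increases the objective by $u(s)$ times
its appeal.

\paragraph{\bf The intended runs.}
Suppose that the rule obeys the following preferences. It makes an improving switch
at some $\beta_i$ or at $o$ if there is one. Failing that, it makes an improving
switch of some $\alpha_i$ to \act{off}. Failing that, it takes the improving action
\act{on} at an $\alpha_i$ of least rank.

Say that a policy \emph{represents} $I$ if $\alpha_i$ and $\beta_i$ are \act{on}
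exactly for $i\in I$. Outside $o$, the improving actions are then the actions
\act{on} at $\alpha_j$ for free $j$, each with appeal $3/2$. The rule takes the $j$
of least rank, and then switches $\beta_j$ \act{on}, with appeal $1$.

Let $I'$ be the next set of the process. Each $i\in I'$ now has
$V(\alpha_i)=V(\beta_i)=1$, because none of its in-neighbours is in $I\cup\{j\}$.
Each evicted $i$ has $V(\alpha_i)=V(\beta_i)=1-\Lambda$. Every other $i$ has
$V(\alpha_i)=-1/2$, so $\beta_i$ stays \act{off}. The rule therefore switches
\act{off} the evicted $\beta_i$, with appeal $\Lambda-1$, and then the evicted
$\alpha_i$, with appeal $\Lambda-3/2$. The result represents $I'$.

If $y$ is inserted before $w$, then the payoff of $a^*$ takes the values $-1,1,0$.
So $a^*$ enters before the next insertion, and never leaves. Otherwise its payoff
takes the values $-1,-2,0$, and it never enters. Hence the run is correct.

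\paragraph{\bf The four rules.}
It remains to check that each rule obeys the preferences at the policies just
described. At these policies, positive appeals lie between $1/2$ and
$2m\Lambda^2\le E$. Moreover, if $\alpha_k$ is \act{off}, then $\beta_k$ is \act{off}
and has no improving action.

For Bland's rule there is nothing to check. For each of the other rules, we show that
a switch at some $\beta_i$ or $o$ wins whenever one is improving. We also show that
otherwise a switch at $\alpha_i$ with appeal $\gamma$ has a score in
$[C\varepsilon_i\gamma/2,\,C\varepsilon_i\gamma]$, where $C$ depends only on the rule
and $m$. This suffices, because consecutive ranks differ by a factor $4$ in
$\varepsilon_i$, and because $4^{-m}(\Lambda-3/2)/2>4^{-1}\cdot3/2$.

\emph{Dantzig's rule.} A switch at $\alpha_i$ has score $\varepsilon_i\gamma\le1/E$,
and every other improving switch has score at least $1/2$.

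\emph{Greatest improvement.} A switch at $\beta_i$ or $o$ has score at least $1/2$. A
switch at $\alpha_i$ with $\beta_i$ \act{off} has score $\varepsilon_i\gamma\le1/E$.
If $\beta_i$ is \act{on}, then $\alpha_i$ has an improving action only when $i$ is
being evicted. Its score is $(\Lambda-3/2)(\varepsilon_i+u(\beta_i))$, which is less
than the score $(\Lambda-1)u(\beta_i)$ of switching $\beta_i$ \act{off}.

\emph{Steepest edge.} The score does not depend on how the direction is scaled, so we
raise the unscaled entering variable by one unit. The coordinates other than the
$\mu_k$ then have $\ell_1$-norm at most $(4m+2)4^mE^3\le E^4$. A switch at $\alpha_i$
changes $\mu_i$ by $E^5/\varepsilon_i$. No improving switch changes any other
$\mu_k$, because the variable \act{off} at $\alpha_k$ is either nonbasic or fixed at
$\varepsilon_k$. So a switch at $\alpha_i$ has a score in the claimed range, with
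$C=E^{-5}$, and this is at most $E^{-6}$. Every other improving switch has score at
least $E^{-4}/2$. \qed

\section{Proof of Lemma~\ref{lem:cc}}\label{app:cc}

All values are integers. If $x_0=0$, let the \emph{current level} be the largest $i$
with $x_i=0$. If $x_0=1$, no level is current. We have $g_i=0$ at the current level,
and $g_k\le-M$ at every other level.

By downward induction on the level, the following hold under every policy. At a level
that is not current, every action \act{down} has payoff at most $-1$. At the current
level, $C_i^v\le0$ and every flag has value at most $1$. For the induction, note that
$C_k^v$ has at most one flag of each level among its leaves, so $C_k^v\le1$. The
payoff of \act{down} at $Y_k^v$ is $2g_k+2C_k^v+1$ if $Z_k$ is \act{up}, and
$g_k+2C_k^v$ if it is \act{down}.

Let $i$ be current. Following the chosen actions at the or-states writes $C_i^v$ as a
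sum of \emph{active} leaves. Each leaf is at most $0$. It equals $0$ exactly if it is
a true literal or a flag that is \act{up}. So $C_i^v=0$ implies that the encoded
formula is true, when flags that are \act{up} count as true. The converse holds when
no or-state has an improving action.

\subsection{The run of Bland's rule}

We show that the counter counts in binary, and that the following invariant holds
whenever it reaches a new value with $x_0=0$:
\begin{itemize}
\item if $x_k=0$, then all flags at level $k$ are \act{up};
\item if $x_k=1$, then $Y_k^v$ is \act{down} if and only if
$v=\Phi(x_1,\dots,x_{k-1},0)$.
\end{itemize}
This is true initially. Suppose that it holds, and let $i$ be current. Since $x_k=1$
for $k>i$, the formula encoded by $C_i^v$ is true if and only if
$v=\Phi(x_1,\dots,x_i)$. The run continues as follows.
\begin{enumerate}
\item The action \act{down} at $Z_i$ is improving, and it has the largest index among
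the improving fast actions. So the others are exhausted first. During this time,
\act{down} at $Y_i^v$ has payoff $2C_i^v+1$. Hence $Y_i^v$ goes \act{down} exactly
for $v=\Phi(x_1,\dots,x_i)$.
\item Then $Z_i$ goes \act{down}, and gets value $1$. From now on, \act{down} at
$Y_i^v$ has payoff $2C_i^v\le0$, so it does not enter. For the flag that is already
\act{down}, $C_i^v$ stays $0$ until the counter changes. This is because its active
or-states have value $0$ and cannot improve, and its active flags stay \act{up}. So
no flag at level $i$ has an improving action.
\item The flags at the levels $k>i$ go \act{up}, with switches at or-states in
between. Then $z_i$ is switched. No flag at a level $k<i$ has moved, because its
action \act{up} has a larger index than the actions at $z_i$.
\end{enumerate}
If $i>0$, this restores the invariant. If $i=0$, then $Y_0^1$ is now \act{down} if and
only if $\Phi$ is true.

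Before the switch at $z_0$, we had $V(Y_0^1)\ge0$, so $a^*$ has not entered. After it,
no flag goes \act{down}, and $V(Y_0^1)\le0$. If $\Phi$ is false, then $V(Y_0^1)=0$
throughout, and $a^*$ never enters. If $\Phi$ is true, then $V(Y_0^1)\le-1$ just after
the switch, so $a^*$ enters at once, and it never leaves.

At the end of the run, all $x_k$ are $1$ and all flags are \act{up}. At each or-state,
the first payoff is at least $-S$ and the second is at most $-M$, so the first action
is used. Hence the run is correct.

\subsection{The leaving variable}

Consider a pivot of this run, in which $a'$ replaces $a$ at the state $s$. We must
show that no basic variable of smaller index than $a$ decreases. By~\eqref{eq:lp},
the only other basic variables that change are those at states $t$ listed before $s$.
The rate of change at $t$ is obtained by expanding $\pay(a')-\pay(a)$ along the
current policy, and summing the products of coefficients over all paths to $t$.

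If $a$ is fast, or $s$ is one of the $z_k$, then all actions at earlier states have
larger indices, and we are done. Otherwise $a$ is \act{up} at a flag of the current
level $i$. The actions at $z_0,\dots,z_i$ have larger indices than $a$, so we may
ignore them.

If $s=Z_i$, then only the counter is affected. For $k>i$, the rate at $z_k$ is at
least $M(2^{n-k}-\sum_{l>k}2^{n-l})=M>0$.

If $s=Y_i^v$, then $Z_i$ is \act{up} and $C_i^v=0$, so all active flags are \act{up}.
The variable \act{up} at $Z_i$ decreases, but its index is larger than that of $a$.
The active or-states and active flags have rate $2$. The expansion stops at these
flags, because \act{up} has a constant payoff. Each of the at most $S$ active literals
contributes at most $2$ in absolute value to the rate at $z_k$. So for $k>i$ this rate
is at least $2M-2S>0$. No other state is affected. \qed

\section{Proof of Lemma~\ref{lem:fair}}\label{app:fair}

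We write $x\approx x'$ for $|x-x'|\le1/50$. Since all values are at most $B$ in
absolute value, every policy satisfies
\[
|R_{i,k}|\le1/B,\qquad \eta(|D_i|+1)\le\delta/4,\qquad 2L\kappa<\eta/2 .
\]
We use (F1) in the following form. If one action at a state has a strictly larger
payoff than the other throughout an epoch, then the state uses it at the end of that
epoch. We say that such an action is \emph{better}.

\subsection{Loops and delay lines}

Fix a vertex, and drop its index. The \emph{halves} of its loop are $c_1,\dots,c_L$
and $c_{L+1},\dots,c_{2L}$. A half or a delay line is \emph{clear} if all of its
states are stopped.

In a complete loop, every state has value $D$. In an incomplete loop, let $c_l$ be
the first stopped state met when walking backwards from the predecessor of $c_k$. Then
\act{go} at $c_k$ has payoff $R_l$ if $l<k$, and $(1-\eta)R_l+\eta D$ otherwise. Also
$|O|\le1/B$. These formulas give the following facts.
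\begin{description}
\item[(L1)] If $D\ge1/2$, then a complete loop has no improving action. If
$D\le-1/2$, then \act{stop} is improving at all states of a complete loop, and an
incomplete loop cannot become complete. The last claim holds because \act{go} at a
sole stopped state $c_k$ has appeal $\eta(D-R_k)$.
\item[(L2)] If $\tau=\rho=0$ and $c_L$ is stopped, then \act{stop} is better
throughout the second half, since $R_k$ increases with $k$.
\item[(L3)] If $\tau=\rho=0$, $D\le-1/2$, and the loop is incomplete, then \act{stop}
is better throughout the loop. Here we also use
$(1-\eta)R_l+\eta D\le-\eta/2<R_k$.
\item[(L4)] If $\tau=0$, $\rho\approx1$, and $c_{2L}$ is stopped, then \act{stop} is
better throughout the first half. Here $R_k$ increases on that half, $R_{2L}=0$, and
$\eta D\le\delta/4<R_1$.
\item[(L5)] If $\tau$, $\rho$, and $D$ all stay $\approx1$ while the loop is
incomplete, then it becomes complete within three full epochs.
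\end{description}
To prove (L5), note that now $R_k-R_{k+1}\ge\delta/2$ for all $k$. So \act{stop} is
better at $c_1$ whenever another state is stopped. After one epoch, either the loop is
complete, or $c_1$ is stopped and stays so until the completing pivot. While $c_1$ is
stopped, \act{go} is better at all other states, so they use it after a second epoch.
Then \act{go} is better at $c_1$.

In a delay line, \act{go} is better at $d_k$ only if $d_1,\dots,d_{k-1}$ all use
\act{go}, because $s_k$ increases with $k$. If $S\le-1/2$, then \act{stop} is better
at all of its states. Similarly, while $\tau=0$, a state that is not the first of its
half can switch to \act{go} only if its predecessor uses \act{go}.

So if a delay line, or a half with $\tau=0$, is clear at some time, then its $k$-th
state can switch to \act{go} only after its first $k-1$ states have done so in order.
By (F2) we obtain:
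\begin{description}
\item[(D)] These $k$ switches are spread over more than $k/K$ epochs.
\end{description}

\subsection{One step of the process}

A \emph{period} starts at the beginning of the run, or just after a pivot that
completes a loop. It ends with the next such pivot, or with the run. We show by
induction that each period meets at most $H+6$ epochs, and that the loops are completed
in the order of the insertion process.

Suppose that the process has just inserted $j$ into $I$, which gives $I'$. The
induction hypothesis at the start of the corresponding period is:
\begin{enumerate}
\item The complete loops are those of $I\cup\{j\}$.
\item All delay lines except that of $j$ are clear.
\item Each half of each incomplete loop $i$ was clear at some time in the previous
period, and $\tau_i$ has been $0$ since then.
\end{enumerate}
In the first period there is no $j$, we have $I=I'=\emptyset$, and everything is clear
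at the start. Let $j'$ be the next vertex to be inserted, if there is one. Let $E_0$ be
the epoch in which the period starts, and let $E_1,E_2,\dots$ be the following epochs.

By (D), and since $\ell=5K$, the states $d_{i,\ell}$ and $d_{i,2\ell}$ with $i\ne j$
stay stopped until the end of $E_4$. By (D) and hypothesis~3, and since $L=2K(H+6)$, the
states $c_{i,L}$ and $c_{i,2L}$ of an incomplete loop stay stopped until the end of
$E_{H+5}$, as long as $\tau_i=0$. We call such a loop \emph{protected}. The period now
proceeds as follows.

\paragraph{\bf Epoch $E_1$.}
Throughout the period, each $i\in I'$ has only incomplete in-neighbours. So
$|O_i-1|\le2m/B$, and its loop stays complete by (L1). Each evicted $i$ has $j$ as its
only complete in-neighbour, so $D_i\approx-1$. By (L1), its loop is incomplete at the
end of $E_1$, and remains so.

\paragraph{\bf Epoch $E_2$.}
The payoff of \act{go} at $p_i$ is now within $8m^2/B$ of an odd integer. That integer
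is $1$ if $i$ is free in $I'$, and negative otherwise. So from the end of $E_2$ to the
end of the period, we have $|S_{j'}-1|\le1/100$, and $S_i\le-1/2$ for all $i\ne j'$.

\paragraph{\bf Epoch $E_3$.}
All delay lines other than that of $j'$ become clear, and they stay clear.

\paragraph{\bf Epoch $E_4$.}
We have $\rho=0$, and $\tau_i=0$ for all $i$. By (L3), both halves of each evicted loop
become clear, so these loops are protected from now on. By (L2), the second half of
every other incomplete loop becomes clear.

If $j'$ does not exist, then $I'=I^*$, and (L3) applies to every incomplete loop. The
policy then agrees with $\sigma^*$ outside $o$, and no action outside $o$ is improving.
In that case this is the last period.

\paragraph{\bf The remaining epochs.}
Otherwise, the prefix of delay line $j'$ that uses \act{go} can only grow. By (F3), the
line is full at the end of $E_{H+2}$. When $d_{j',\ell}$ switches to \act{go}, the later
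states of the line are all stopped. By (F2), a full epoch passes before $d_{j',2\ell}$
switches. In that epoch $\rho\approx1$ and every $\tau_i$ is $0$. So by (L4), the first
half of every incomplete loop becomes clear.

Once the line is full, we have $\tau_{j'}\approx1$. Also $D_{j'}\approx1$, because $j'$
is free. By (L5), loop $j'$ is completed by the end of $E_{H+5}$. All other incomplete
loops are protected until then. This ends the period, and the three hypotheses hold
again.

\subsection{The output}

There are at most $2^m$ periods, so we have only used the first $2^m(H+6)$ epochs. Once
$y$ has been inserted, its in-neighbours are never inserted. Their loops are therefore
protected for the rest of the run, and their outputs equal $R_{i,2L}=0$. So $O_y$ is
exactly $1$ from then on, and the same holds for $w$.

The payoff of $a^*$ is thus negative before loop $y$ is completed, and exactly $0$ once
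both loops are complete. If $\Phi$ is false, then $a^*$ never enters. If $\Phi$ is true,
then its payoff is $\approx1$ between the two completions, and this interval contains a
full epoch. So $a^*$ enters and never leaves. \qed

\section{Proof of Lemma~\ref{lem:clock}}\label{app:clock}

\paragraph{\bf The signals.}
A loop is complete if neither side is stopped. Let $\xi=7/B^2$. Since all values are at
most $B$ in absolute value, the values in an incomplete loop are within $\xi$ of $0$,
and those in a complete loop $(k,b)$ are within $\xi$ of $D_{k,b}$.

Call a policy \emph{consistent} with $t$ if every loop that is set in $t$ is complete,
and every other complete loop is set in $t-1$. For $t=0$, we require that no loop is
complete. Let $k^*$ be the position of the lowest $1$ in $t$, with $k^*=0$ for $t=0$.

For $k\ge k^*$, the complete loops of bit $k$ are exactly those set in $t$. By downward
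induction, $X_k$ is within $(2^{h-k+1}-2)\xi\le1/B$ of bit $k$ of $t$. For $k<k^*$, at
most one loop $(k,b)$ is complete, and its $b$ differs from bit $k+1$ of $t$. Again by
downward induction, this loop has $D_{k,b}\le-1/2$, so $X_k\le1/B$. In both cases
$|X_k|\le2|X_{k+1}|+1+2\xi$, which gives $|X_k|\le2^{h+1}$.

So a consistent policy satisfies the bounds on $X_k$ in the lemma. It also has
$(-1)^t\rho\ge1/2$. Moreover, $D_{k,b}\ge1/2$ if $b$ is bit $k+1$ of $t$, and
$D_{k,b}\le-1/2$ otherwise.

\paragraph{\bf The appeals.}
Consider a policy consistent with $t$. Call side $t\bmod2$ \emph{low}, and the other side
\emph{high}. The payoff of \act{stop} is $-\delta|\rho|$ on the low side and
$\delta|\rho|$ on the high side. Since $\eta=\delta^2$, the following hold in each loop.
\begin{enumerate}
\item[(a)] If exactly one side is stopped, then \act{go} and $\act{go}'$ on that side have
appeals $\eta(2-\eta)(D_{k,b}+\zeta)$ with $|\zeta|\le1/B$. So they have the sign of
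$D_{k,b}$. On the other side, \act{stop} is improving if and only if that side is high.
\item[(b)] If both sides are stopped, then $\act{go}'$ is improving on the low side.
\item[(c)] If the loop is complete, then \act{stop} is improving on either side if and
only if $D_{k,b}<0$.
\item[(d)] At each side, $\pay(\act{go})-\pay(\act{go}')$ has the sign of $V(p)$. This is
positive if $p$ uses action $t\bmod2$. Otherwise it is negative, and that action is
improving.
\end{enumerate}

\paragraph{\bf One round.}
Let $e=t\bmod2$ and $c=\lfloor(t-1)/2\rfloor$. We show by induction that in round $t$ each
action of group $e$ enters exactly once, and no action of group $1-e$ enters. We also show
that each action \act{stop} enters at most once in the two rounds $2c+1$ and $2c+2$
together.

By induction, group $e$ has count $c$ at the start of round $t$. Group $1-e$ has count
$c+1$ if $e=0$. If $e=1$, it has count $c$ and larger indices. An action \act{stop} that
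has not yet entered in this pair of rounds has count at most $c$. So Zadeh's rule prefers
these actions \act{stop} first, and then the actions of group $e$ that have not yet entered
in this round, in index order. The round has four stages.
\begin{enumerate}
\item At $\sigma_{t-1}$, by (a), (c), and (d), the only improving actions are \act{go} and
$\act{go}'$ on side $e$ of incomplete loops with $D_{k,b}>0$. There is one such loop for
each zero bit of $t-1$. The rule takes $\act{go}'$ at the lowest one, which is bit $k^*$.
The policy is now consistent with $t$, side $e$ is low, and $V(p)<0$.
\item Consider a loop that is not set in $t$. If it is incomplete, then side $1-e$ stops,
by (a). If it is complete, then one side stops, by (c). If that is side $e$, then side
$1-e$ stops as well, by (a). At the end, side $1-e$ is stopped in exactly the loops that
are not set in $t$. No action \act{stop} is improving for the rest of the round.
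\item In every loop except the one completed in stage~1, side $e$ uses \act{go}, or both
sides are stopped. By (d) and (b), $\act{go}'$ is improving on side $e$, and it enters. No
loop becomes complete.
\item Action $e$ enters at $p$. Now $V(p)>0$, so by (d) \act{go} enters on side $e$ of
every loop. The policy is then $\sigma_t$.
\end{enumerate}

It remains to check that no action \act{stop} is needed twice in a pair of rounds. In an
odd round $t$, every loop set in $t-1$ is set in $t$. So only side $0$ stops, and only in
loops that are not set in $t$. In round $t+1$, side $0$ has an improving action \act{stop}
only in loops that were set in $t$. Side $1$ stops only in the even round.

Finally, $2^h-1$ has no zero bit, so no action is improving at $\sigma_{2^h-1}$. \qed

\section{Proof of Lemma~\ref{lem:zadeh}}\label{app:zadeh}

The payoffs in the clock do not involve the other states. Whenever Zadeh's rule picks a
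clock action, it therefore picks the one that it would pick on the clock alone. So
Lemma~\ref{lem:clock} describes the clock throughout the run.

In particular, $|V(z)|\le1+2/B$. By induction on $i$, every payoff at $v_i$ is at most
$3M^{2i+1}$ in absolute value, and the payoff of \act{in} is at most
$1+6mM^{2i-1}\le M^{2i}$ in absolute value.

\paragraph{\bf The warm-up.}
Before round $2^{h-1}$, the state $z$ stays \act{on}, and $|V(z)-1|\le2/B$. The payoff of
$a^*$ is negative. The payoff of \act{out} at $v_i$ is below $-0.9M^{2i+1}$. The payoff of
\act{idle} exceeds $M^{2i}$ if bit $k(i)$ is $1$, and otherwise lies strictly between
$-0.5M^{2i+1}$ and $-M^{2i}$. So \act{out} never enters, and bit $k(i)$ determines which of
\act{in} and \act{idle} is better.

Suppose that this bit changes in round $t$. Since $k(i)\ge4$, we have $t\ge16$, and the
action that becomes improving at $v_i$ has count at most $t/32<\lfloor(t-1)/2\rfloor$. So
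it enters before the round ends. Hence \act{in} enters at $v_i$ once for each positive
multiple of $2^{k(i)+1}$ below $2^{h-1}$. Its count at the end of the warm-up is
\[
2^{h-2-k(i)}-1=2^{m+1+r(i)}-1 .
\]

\paragraph{\bf The transition.}
After the first pivot of round $2^{h-1}$, we have $|V(z)+1|\le2/B$. Now \act{out} is the
strictly best action at every $v_i$, and \act{off} is improving at $z$. These actions have
count $0$ and the smallest indices. So all actions \act{out} enter, and then $z$ switches
\act{off}. The payoff of \act{on} at $z$ stays negative, so $V(z)=0$ for the rest of the
run. From now on, \act{out} has payoff $0$, \act{idle} has payoff below $-1$, and $a^*$ has
payoff $2O_y-O_w-1$.

\paragraph{\bf The simulation.}
The insertion process has fewer than $2^m$ steps. So, as long as the run simulates it, each
action \act{out} has count at most $2^m$, which is below the count of every action \act{in}.
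Also, the counts of the actions \act{in} remain ordered by rank.

Suppose that $v_i$ uses \act{in} for $i\in I$, and \act{out} otherwise. This holds for
$I=\emptyset$ after the transition. The improving actions at the $v_i$ are the actions
\act{in} at the free vertices, and the one of least rank enters first. The evicted vertices
then have value $-1$, and the other vertices that use \act{in} have value $1$. So the evicted
vertices switch to \act{out} before another action \act{in} enters. No value is below $-1$,
so \act{idle} never enters. This simulates one step of the process.

If $\Phi$ is false, then the payoff of $a^*$ is never positive after the transition. If
$\Phi$ is true, then it equals $1$ after $y$ is inserted. Since $a^*$ has count $0$, it enters
before $w$ is inserted. Its payoff then becomes $0$, so it never leaves, and the run ends at
$\sigma^*$. \qed

\end{document}
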